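\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcU}{\mathcal{U}}

\title[Ergodicity of infinite crystals]{A bracket criterion for ergodicity of infinite anharmonic crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an infinite anharmonic crystal becomes mixing when a single one of its atoms is coupled to a heat bath. This holds in every dimension, at every temperature, in every pure phase and for arbitrarily weak coupling, although all other atoms obey Newton's equations. The result follows from a criterion for infinite systems of stochastic differential equations (SDEs) which have additive noise and polynomial drift and preserve a Gibbs measure. The criterion involves Lie brackets only. It requires no controllability, no Lyapunov function and no dissipation away from the noise. The same brackets give convergence of time averages at the rate $T^{-1/2}$ uniformly in the volume. For baths on arbitrarily sparse sets they give relaxation from states far from equilibrium and, for chains, uniqueness of the tempered invariant measure.
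\end{abstract}

\maketitle

\section{Introduction}

Our aim is to determine how little noise is needed to make an infinite conservative system ergodic. We consider SDEs in infinitely many variables with polynomial drift and additive noise. The main example is a crystal of anharmonic oscillators in which one atom is subject to friction and a random force. We reduce the ergodicity of such a system to a computation of Lie brackets, each of which involves finitely many variables.

In finite dimensions, Herzog and Mattingly \cite{HeM}, building on Jurdjevic and Kupka \cite{JK}, showed that a computation of this kind can settle global questions such as positivity of densities and unique ergodicity. Infinite-dimensional theories of degenerate noise have been developed for parabolic equations \cite{HaM11,GHM} and for dissipative lattices \cite{LZ}. They rely on damping of the directions which are not forced. A crystal has no such damping, and much less is known about it. Its dynamics was constructed by Lanford, Lebowitz and Lieb \cite{LLL}, but the approach to equilibrium remains a basic open problem; see \cite{PR} for a recent account. Mixing without noise is known for solvable models, such as harmonic crystals \cite{LL} and the KdV equation \cite{ZL}. For anharmonic crystals, the results of Fritz \cite{Fr} and of Fritz, Funaki and Lebowitz \cite{FFL} require noise at every site. Finite networks with few baths have been studied extensively \cite{EPR,CE,CEHR}, under conditions on the graph or on the couplings. The estimates there do not survive the infinite-volume limit, and even a short chain may have no spectral gap \cite{HaM09}.

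Applied to the standard models, our criterion gives the following results.
\begin{enumerate}[(1)]
\item With \emph{one} bath, every pure phase of a polynomial anharmonic crystal on $\ZZ^d$ is mixing, and its correlations have absolutely continuous spectrum. Disorder and phase coexistence are allowed (Theorem \ref{thm:crystal}).
\item With one bath at the end of a Fermi--Pasta--Ulam--Tsingou (FPUT) chain, time averages of all smooth local observables converge at the optimal rate $T^{-1/2}$. The constant does not depend on the length of the chain, which may be infinite (Corollary \ref{cor:fput}).
\item With baths on an arbitrarily sparse sublattice, the $\phi^4$ crystal relaxes from any other temperature on a time scale independent of its size (Theorem \ref{thm:quench}).
\item With baths on any set of sites which is unbounded in both directions, the infinite $\phi^4$ chain has exactly one tempered invariant measure (Theorem \ref{thm:unique}).
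\end{enumerate}
We know of no earlier mixing theorem for an infinite anharmonic crystal in which noise and friction act on finitely many atoms only. We do not solve the problem without noise, and all baths in this paper have the same temperature.

Several of our tools are borrowed. That an invariant measure can replace a control argument was observed in finite dimensions by Hairer \cite{Ha}. Passing from zero entropy production to the Gibbs property by means of commutators is the method of \cite{Fr,FFL,LO}, and the summation over boundaries in Theorem \ref{thm:unique} is due to Holley and Stroock \cite{HS}. Our construction of the dynamics follows \cite{LLL}, and inequality \eqref{eq:exp} is a form of a standard Feynman--Kac bound \cite{KL}. Polynomial brackets were used to separate the neighbors of a site by Cuneo and Eckmann \cite{CE}. The main point of this paper is that the bracket condition has a dual form: an exact identity which expresses a local observable far from the noise as a time derivative plus a divergence in the noisy directions. It makes hypoelliptic estimates and compactness unnecessary.

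Section \ref{sec:main} introduces notation and states the general results. Section \ref{sec:ex} applies them to examples. Section \ref{sec:proofs} explains the idea of the proofs, gives an example where the hypotheses fail, and proves the general results. Two analytic lemmas are proved in the Appendix.

\section{Notation, Terminology and Main Results}\label{sec:main}

Let $I\subset\ZZ^d\times\{1,\dots,k\}$ be finite or infinite. The symbols $|i|$ and $|i-j|$ refer to the maximum norm of the $\ZZ^d$ components. We study equations on $\RR^I$ of the form
\begin{equation}\label{eq:sde}
dx_i=a_i(x)\,dt-\gamma_i\,\partial_iH(x)\,dt+\sqrt{2\gamma_i}\,dW_i,\qquad i\in I.
\end{equation}
The $W_i$ are independent Brownian motions and the constants $\gamma_i\ge0$ are bounded. The set $\mcN=\{i:\gamma_i>0\}$ of noisy coordinates may be a single point. The energy is a formal sum $H=\sum_iH_i$, and
\[
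a_i=\sum_j\big(J_{ij}\,\partial_jH-\partial_jJ_{ij}\big),\qquad J_{ij}=-J_{ji}.
\]
Here $H_i$ and $J_{ij}$ are polynomials with uniformly bounded degrees and coefficients. For some $R\ge1$ they involve only the variables $x_l$ with $|l-i|\le R$, and $J_{ij}=0$ if $|i-j|>R$. When $J$ is constant, the vector field $A=\sum_ia_i\partial_i$ is Hamiltonian.

Let $\mcF$ be the space of smooth functions of finitely many coordinates which, along with all their derivatives, grow at most polynomially. By a \emph{polynomial vector field} we mean a finite sum $V=\sum v_i\partial_i$ with polynomial coefficients. For $\phi\in\mcF$ define
\[
\delta_i\phi=\partial_i\phi-(\partial_iH)\phi,\qquad \delta_V\phi=\sum_i\delta_i(v_i\phi).
\]
The generator of \eqref{eq:sde} acts on $\mcF$ as
\begin{equation}\label{eq:gen}
L=A+\sum_{i\in\mcN}\gamma_i\,\delta_i\partial_i.
\end{equation}

For finite $\Lambda\subset I$, let $H^\Lambda$ be the sum of those $H_i$ which depend on $x_\Lambda$. A probability measure is \emph{Gibbs} if, for each such $\Lambda$, the conditional law of $x_\Lambda$ given the other coordinates has density proportional to $e^{-H^\Lambda}$. A measure $\mu$ is \emph{tempered} if $\sup_i\mu(|x_i|^p)<\infty$ for all $p\geq1$. A \emph{pure phase} is a tempered Gibbs measure with trivial tail $\sigma$-algebra.

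If $x(0)$ is distributed according to a tempered Gibbs measure $\mu$, then \eqref{eq:sde} has a unique solution of moderate growth in $i$, and this solution is a stationary Markov process (Lemma \ref{lem:dyn}). We write $\E_\mu$ for its expectation, and $\E_\nu$ when the initial law is $\nu\ll\mu$. The \emph{spectral measure} $\sigma_f$ of a real $f\in L^2(\mu)$ is defined by
\[
\E_\mu\big[f(x(0))f(x(t))\big]=\int e^{\sqrt{-1}\,\omega t}\,\sigma_f(d\omega).
\]

We now define the vector fields on which everything depends. Let $\mcC$ be the smallest set of polynomial vector fields which contains $\partial_i$ for $i\in\mcN$ and satisfies
\begin{equation}\label{eq:rules}
V,W\in\mcC,\ \ P\text{ a polynomial}\quad\Longrightarrow\quad V+PW,\ [V,W],\ [A,V]\in\mcC.
\end{equation}
The bracket $[A,V]$ is a polynomial vector field because the range $R$ is finite. Let $\mcC^+$ be the smallest set which has these properties and also obeys the cancellation rule
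\begin{equation}\label{eq:cancel}
P\partial_i\in\mcC^+,\ \ P\not\equiv0,\ \ \partial_iP\equiv0\quad\Longrightarrow\quad\partial_i\in\mcC^+.
\end{equation}

\begin{remark}
For finite $I$, the set $\mcC$ contains the cone of constant vector fields used in \cite{HeM}. Brackets of even order are one-sided there. Here parity plays no role, and nonconstant vector fields may be used freely.
\end{remark}

The main general result is the following.

\begin{theorem}\label{thm:mix}
Suppose that $\partial_i\in\mcC^+$ for all $i\in I$, and let $\mu$ be a pure phase.
\begin{enumerate}[(a)]
\item The measure $\sigma_f$ is absolutely continuous for every $f\in L^2(\mu)$ with $\mu(f)=0$, and the stationary process is mixing.
\item For every probability measure $\nu\ll\mu$ and every bounded measurable $f$,
\[
\lim_{t\to\infty}\E_\nu f(x(t))=\mu(f).
\]
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:closure}
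The proof uses the hypothesis only through one consequence: each $\delta_i\phi$, $\phi\in\mcF$, lies in the closed span in $L^2(\mu)$ of $\{\delta_V\psi:V\in\mcC^+,\ \psi\in\mcF\}$.
\end{remark}

Directions which are reached without cancellation come with a rate.

\begin{theorem}\label{thm:rate}
Let $f$ be a finite sum of terms $\delta_V\phi$ with $V\in\mcC$ and $\phi\in\mcF$. Then there are $\psi\in\mcF$ and finitely many $\chi_i\in\mcF$ such that
\begin{equation}\label{eq:decomp}
f=L\psi+\sum_{i\in\mcN}\delta_i\chi_i.
\end{equation}
For every tempered Gibbs measure $\mu$ and all $T\ge1$,
\[
\E_\mu\Big|\frac1T\int_0^Tf(x(t))\,dt\Big|^2\le\frac{12}T\,\mu\Big(\psi^2+\sum_{i\in\mcN}\big(\gamma_i(\partial_i\psi)^2+\gamma_i^{-1}\chi_i^2\big)\Big).
\]
\end{theorem}

The last general result concerns measures which may be singular with respect to every Gibbs measure. We call a polynomial vector field $V$ \emph{null} for $\nu$ if $\nu(\delta_V\phi)=0$ for all $\phi\in C_c^\infty(\RR^\Lambda)$, whenever the finite set $\Lambda\subset I$ is large enough.

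\begin{theorem}\label{thm:rigid}
Suppose that $\partial_i\in\mcC$ for all $i\in I$. Let $\nu$ be a probability measure such that each $a_i$ is integrable and $\nu(A\phi)=0$ for all finite $\Lambda$ and all $\phi\in C_c^\infty(\RR^\Lambda)$. If $\partial_i$ is null for $\nu$ for every $i\in\mcN$, then $\nu$ is Gibbs.
\end{theorem}

\section{Examples}\label{sec:ex}

In the mechanical examples $H=\beta\mcH$, where $\mcH$ is the Hamiltonian and $\beta>0$ is the inverse temperature. To place a \emph{bath} at a site $y$ means to add
\[
-\gamma p_y\,dt+\sqrt{2\kappa}\,dW_y,\qquad\kappa=\gamma/\beta,
\]
to the equation for the momentum $p_y$. The constant $\gamma>0$ is arbitrary.

\begin{example}
Let $V$ be a polynomial of even degree $m\ge2$ with positive leading coefficient. The FPUT chain on the half-line is
\begin{equation}\label{eq:fput}
\dot r_y=p_{y+1}-p_y,\qquad\dot p_y=V'(r_y)-V'(r_{y-1}),\qquad y\ge0,
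\end{equation}
where terms with index $-1$ are omitted. A linear term in $V$ represents a constant force on the end. We have $\mcH=\sum_y(p_y^2/2+V(r_y))$ and $J_{r_y,p_{y+1}}=-J_{r_y,p_y}=\beta^{-1}$. The Gibbs measure $\mu$ is a product measure, hence a pure phase.

\begin{corollary}\label{cor:fput}
With a single bath at $y=0$, the conclusions of Theorem \ref{thm:mix} hold. Moreover, for every $f\in\mcF$ there is $C_f$ such that
\[
\E_\mu\Big|\frac1T\int_0^Tf(x(t))\,dt-\mu(f)\Big|^2\le\frac{C_f}T,\qquad T\ge1.
\]
The same constant works for all sufficiently long finite chains.
\end{corollary}

\begin{proof}
We have $[\partial_{p_y},A]=\partial_{r_{y-1}}-\partial_{r_y}$. Bracketing $A$ with $\partial_{r_y}$ exactly $m-1$ times gives a nonzero constant multiple of $\partial_{p_y}-\partial_{p_{y+1}}$. By induction, all coordinate fields lie in $\mcC$.

Integrating out one variable at a time, write $f-\mu(f)$ as a finite sum of functions $f_i\in\mcF$, where $f_i$ has mean zero in $x_i$. If the law of $x_i$ has density proportional to $e^{-h}$, put
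\[
\phi_i=e^{h(x_i)}\int_{-\infty}^{x_i}f_ie^{-h}=-e^{h(x_i)}\int_{x_i}^\infty f_ie^{-h}.
\]
Then $\delta_i\phi_i=f_i$. The two formulas give polynomial bounds as $x_i\to-\infty$ and $x_i\to\infty$ respectively, so $\phi_i\in\mcF$ and Theorem \ref{thm:rate} applies. The identity \eqref{eq:decomp} involves finitely many sites. It therefore holds unchanged in every sufficiently long finite chain, and the relevant marginal of $\mu$ is also unchanged.
\end{proof}

The rate cannot be improved. For $f=Lp_0$ the time integral equals $p_0(T)-p_0(0)-\sqrt{2\kappa}\,W_0(T)$.
\end{example}

\begin{example}
The inviscid Lorenz 96 model on $\ZZ$ has
\[
a_j=x_{j-1}(x_{j+1}-x_{j-2}).
\]
It fits our setting with $H=\sum x_j^2/2$ and $J_{j,j+1}=x_{j-1}$.

\begin{corollary}
If $\mcN=\{0,1\}$, the conclusions of Theorem \ref{thm:mix} hold for the standard Gaussian product measure.
\end{corollary}

\begin{proof}
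We compute
\[
[\partial_j,A]=x_{j-2}\partial_{j-1}+(x_{j+2}-x_{j-1})\partial_{j+1}-x_{j+1}\partial_{j+2}.
\]
Hence $[\partial_{j+1},[\partial_j,A]]=-\partial_{j+2}$. If $\partial_j,\partial_{j+1}\in\mcC^+$, we obtain first $\partial_{j+2}$, then $x_{j-2}\partial_{j-1}$, and then $\partial_{j-1}$ by \eqref{eq:cancel}.
\end{proof}
\end{example}

\begin{example}
We turn to crystals. The sites $y$ range over a connected subset of $\ZZ^d$, and $y\sim z$ denotes a nearest-neighbor bond. With $q_y,p_y\in\RR$, let
\[
\mcH=\sum_y\frac{p_y^2}2+\mcU(q),\qquad\mcU(q)=\sum_yU_y(q_y)+\sum_{y\sim z}V_{yz}(q_y-q_z),
\]
and let $A$ be the vector field $\dot q=p$, $\dot p=-\nabla\mcU$. The potentials are polynomials with uniformly bounded degrees and coefficients. They may vary from site to site. We call the crystal \emph{anharmonic} if either
\begin{enumerate}[(i)]
\item every $V_{yz}$ has degree at least $4$, or
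\item every $V_{yz}$ has degree $2$ and every $U_y$ has degree at least $4$.
\end{enumerate}

\begin{theorem}\label{thm:crystal}
If an anharmonic crystal has at least one bath, then the conclusions of Theorem \ref{thm:mix} hold for each of its pure phases.
\end{theorem}

\begin{proof}
For a finitely supported family $F=(F_y)$ of polynomials in $q$, put $X_F=\sum F_y\partial_{p_y}$. For a finitely supported family $c$ of constants, put $Q_c=\sum c_y\partial_{q_y}$. Direct computation gives
\begin{equation}\label{eq:brackets}
[X_c,A]=Q_c,\qquad[Q_c,A]=-X_{(\nabla^2\mcU)c},\qquad[X_G,[X_F,A]]=-X_{F\circ G},
\end{equation}
where $F\circ G=F\cdot\nabla G+G\cdot\nabla F$ is the symmetric product of mechanical control theory \cite{LM}.

Suppose that $\partial_{p_z}\in\mcC^+$, and let $O$ be the set of neighbors of $z$. By connectedness and the first identity in \eqref{eq:brackets}, it suffices to prove that $\partial_{p_y}\in\mcC^+$ for each $y\in O$.

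The first two identities give $X_F\in\mcC^+$, where $F_y=\partial_{q_y}\partial_{q_z}\mcU$ for $y\in O$ and $F_y=0$ otherwise. Here we have subtracted the component along $\partial_{p_z}$. In case (i), $F_y$ is a polynomial of degree at least $2$ in the single variable $s_y=q_y-q_z$.

In case (ii) the $F_y$, $y\in O$, are nonzero constants. Applying the same two identities to $c=F$ gives $X_G\in\mcC^+$ with $G_y=F_yU_y''(q_y)+\text{const}$. The family $G\circ G$ has components $(G_y^2)'$. These vanish off $O$, and on $O$ they are polynomials of degree at least $3$ in $s_y=q_y$. We rename this family $F$.

In both cases $F$ is supported on $O$, and $F_y$ is a polynomial in $s_y$ of degree $d_y\ge2$. Define $F^1=F$ and $F^{n+1}=F\circ F^n$, so that $X_{F^n}\in\mcC^+$. Since $F_y^{n+1}=(F_yF_y^n)'$, the degree of $F_y^n$ is $n(d_y-1)+1$. For each $y\in O$, the polynomials $F_y^1,\dots,F_y^{|O|}$ are therefore linearly independent. We can thus choose the numbers $s_y$ one after another so that the vectors $(F_y^n(s_y))_{n\le|O|}$ are linearly independent. This shows that
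\[
P=\det\big(F_y^n\big)_{n\le|O|,\,y\in O}
\]
is a nonzero polynomial. By Cramer's rule, $P\partial_{p_y}\in\mcC^+$ for $y\in O$. Since $P$ does not depend on the momenta, \eqref{eq:cancel} finishes the proof.
\end{proof}

\begin{remark}
The FPUT chain \eqref{eq:fput} on the whole line, with $m\ge4$ and one bath, is mixing as well. The computation in case (i) applies with $\partial_{q_y}=\partial_{r_{y-1}}-\partial_{r_y}$. It shows that $\mcC^+$ contains all $\partial_{p_y}$ and all $\partial_{r_y}-\partial_{r_z}$. For distant $z$ we have $(\delta_{r_y}-\delta_{r_z})\phi=\delta_{r_y}\phi+\beta V'(r_z)\phi$. The variables $V'(r_z)$ are independent and centered, so averaging over $z$ recovers $\delta_{r_y}\phi$ in $L^2(\mu)$. Now use Remark \ref{rem:closure}.
\end{remark}
\end{example}

\begin{example}\label{ex:phi}
We look more closely at the homogeneous crystal on $\ZZ^d$,
\begin{equation}\label{eq:phi}
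\dot q_y=p_y,\qquad\dot p_y=(\Delta q)_y-U'(q_y).
\end{equation}
Here $\Delta$ is the lattice Laplacian, and $U$ is a polynomial of even degree $m\ge4$ with positive leading coefficient. The case $m=4$ is the $\phi^4$ crystal. Pure phases exist at every temperature \cite{BHK}. Let $B\subset\ZZ^d$ be the set of baths.

\begin{lemma}\label{lem:everywhere}
If $B$ contains $d+1$ affinely independent sites, then all coordinate fields lie in $\mcC$.
\end{lemma}

\begin{proof}
Let $\mcE=\{F:X_F\in\mcC\}$. This is a vector space closed under $\circ$. Let $\mcS$ be the collection of finite sets $O$ whose indicator $1_O$ lies in $\mcE$. We must show that $\mcS$ contains all singletons.

If $c\in\mcE$ is a family of constants, then bracketing $A$ with $Q_c$ once, $m-2$ times and $m-1$ times gives
\begin{equation}\label{eq:three}
\Delta c-U''(q)c,\qquad U^{(m-1)}(q)c^{m-2},\qquad c^{m-1}\quad\in\ \mcE,
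\end{equation}
with products taken site by site. Let $O\in\mcS$. The second family shows that $q1_O\in\mcE$. Since $(q1_O)\circ1_{O'}=1_{O\cap O'}$, the collection $\mcS$ is closed under intersections, hence also under unions and differences.

For $y\notin O$, let $n_O(y)$ be the number of neighbors of $y$ in $O$, and put $n_O=0$ on $O$. The map $M:G\mapsto(q1_O)\circ G$ multiplies a component $q_y^j$ at $y\in O$ by $j+1$, and it annihilates constant components off $O$. Applying $\prod_{j=1}^{m-1}(1-M/j)$ to $\Delta1_O-U''(q)1_O$ therefore gives $n_O\in\mcE$. By \eqref{eq:three}, all the powers $(n_O/\max n_O)^{(m-1)^j}$ lie in $\mcE$. Their limit is the indicator of the set where $n_O$ is maximal, and it lies in $\mcE$ because the powers span a finite-dimensional subspace. Subtracting and repeating, we see that every set $\{n_O=j\}$, $j\ge1$, lies in $\mcS$. By iteration, so does every level set of the graph distance to $O$.

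Suppose that $0\in B$. The $\ell^1$ balls $K_n$ about $0$ then lie in $\mcS$. On $K_n\setminus K_{n-1}$, the function $n_{K_{n-1}}$ counts the nonzero coordinates of a site. Hence the set $Z_{j,n}$ of sites in $K_n$ with at most $j$ nonzero coordinates lies in $\mcS$. For $y\in K_n$, the distance to $Z_{j,n}$ is the sum of the $d-j$ smallest of the numbers $|y_1|,\dots,|y_d|$. These distances determine the Euclidean norm of $y$.

Thus, for each bath and each site $y$, some member of $\mcS$ contains $y$ and lies on a Euclidean sphere centered at that bath. Spheres with $d+1$ affinely independent centers have at most one common point. So $\{y\}\in\mcS$.
\end{proof}

\begin{remark}
With these $d+1$ baths, Theorem \ref{thm:rate} shows that the time average of the kinetic temperature $p_y^2$ of every atom converges at the rate $T^{-1/2}$, since $1-\beta p_y^2=\delta_{p_y}p_y$. Theorem \ref{thm:rigid} gives a statement with no noise at all. A tempered stationary state of \eqref{eq:phi} is Gibbs as soon as each of these $d+1$ momenta is centered Gaussian with variance $\beta^{-1}$ and independent of all other coordinates.
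\end{remark}

We next start far from equilibrium. Fix $\ell\ge1$ and $h>0$. Consider \eqref{eq:phi} on a discrete torus whose side $N$ is a multiple of $\ell$, with baths at the points of $\ell\ZZ^d$. Take any initial law whose entropy relative to the Gibbs measure $\mu^N$ of the torus is at most $hN^d$. The Gibbs measure at any other temperature qualifies for a suitable $h$. Let $\bar\nu_{N,T}$ be the law of $x(t)$, averaged over $t\in[0,T]$ and over translations in $\ell\ZZ^d$. We regard it as a law on periodic configurations on $\ZZ^d$.

\begin{theorem}\label{thm:quench}
The measures $\bar\nu_{N,T}$ are tight. Every limit point as $N\to\infty$ and $T\to\infty$, at arbitrary relative rates, is a Gibbs measure at the temperature of the baths.
\end{theorem}

\begin{proof}
For a functional $Y$ of the path, the entropy inequality reads
\begin{equation}\label{eq:ent}
\E Y\le hN^d+\log\E_{\mu^N}e^Y.
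\end{equation}
Take $Y=\beta\mcH(x(t))/2$. The logarithm of the partition function is $O(N^d)$ at each temperature, so $\bar\nu_{N,T}(p_y^2+q_y^m)\le C$ uniformly in $y$, $N$ and $T$. This gives tightness. It also gives uniform integrability of the right-hand sides of \eqref{eq:phi}.

Let $y$ be a bath, and let $\chi$ be smooth and compactly supported in finitely many variables, one of which is $p_y$. We use \eqref{eq:exp} below with constant $\theta$, attaching to each bath the corresponding translate of $\chi$. Combined with \eqref{eq:ent}, it gives for large $N$
\[
\theta\,\bar\nu_{N,T}(\delta_{p_y}\chi)\le\frac{h\ell^d}T+\frac{\theta^2}\kappa\|\chi\|_\infty^2.
\]
Choosing $\theta=\pm T^{-1/2}$, we see that $\partial_{p_y}$ is null for every limit point $\nu$. For $\phi\in C_c^\infty(\RR^\Lambda)$, It\^o's formula gives $|\bar\nu_{N,T}(L\phi)|\le2\|\phi\|_\infty/T$. By \eqref{eq:gen}, the last display with $\chi=\partial_{p_y}\phi$, and uniform integrability, $\nu(A\phi)=0$. Lemma \ref{lem:everywhere} and Theorem \ref{thm:rigid} finish the proof.
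\end{proof}

Finally, we remove all assumptions on entropy. An \emph{invariant measure} is the one-time law of a stationary solution of \eqref{eq:sde}. For a box $\Lambda\subset\ZZ^d$, let $\partial\Lambda$ be the set of its sites which have a neighbor outside it.

\begin{theorem}\label{thm:unique}
Suppose that there are boxes $\Lambda_n$ such that
\[
\Lambda_{n-1}\subset\Lambda_n\setminus\partial\Lambda_n,\qquad\partial\Lambda_n\subset B,\qquad\sum_n|\partial\Lambda_n|^{-1}=\infty.
\]
Then every tempered invariant measure is Gibbs. In particular, if $d=1$ and $B$ is unbounded above and below, there is exactly one tempered invariant measure.
\end{theorem}

For $d=2$ the hypothesis holds for concentric squares of side about $n\log n$, so $B$ may again have density zero. The proof uses the Fisher information
\[
I_y(\Lambda)=\sup\big\{\nu(\delta_{p_y}\phi)^2:\phi\in\mcF\text{ depends only on sites in }\Lambda,\ \nu(\phi^2)\le1\big\}
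\]
and the following entropy balance, which is proved in the Appendix.

\begin{lemma}\label{lem:balance}
Let $\nu$ be a tempered invariant measure. There is $C$ such that, for every box with $\partial\Lambda\subset B$,
\[
\sum_{y\in B\cap\Lambda}I_y(\Lambda)\le C\sum_{y\in\partial\Lambda}I_y(\Lambda)^{1/2}<\infty.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $D_n=\sum_{y\in B\cap\Lambda_n}I_y(\Lambda_n)$. Since $I_y(\Lambda)$ increases with $\Lambda$, the lemma and the Cauchy--Schwarz inequality give
\[
D_n^2\le C^2|\partial\Lambda_n|\,(D_n-D_{n-1}).
\]
If some $D_{n_0}$ were positive, then $D_{n-1}^{-1}-D_n^{-1}\ge C^{-2}|\partial\Lambda_n|^{-1}$ for $n>n_0$. This contradicts the divergence of the series. So $\nu(\delta_{p_y}\phi)=0$ for all $y\in B$ and $\phi\in\mcF$. Invariance gives $\nu(L\phi)=0$, hence $\nu(A\phi)=0$. By Lemma \ref{lem:everywhere} and Theorem \ref{thm:rigid}, $\nu$ is Gibbs.

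When $d=1$, the transfer operator of the chain is a symmetric Hilbert--Schmidt operator with positive kernel, so it has a simple dominant eigenvalue. The Gibbs distributions on growing intervals therefore converge to one tempered limit, uniformly over bounded boundary values. Under a tempered measure the boundary values are tight. This limit is thus the only tempered Gibbs measure, and it is invariant by Lemma \ref{lem:dyn}.
\end{proof}
\end{example}

\section{Proof of Main Results}\label{sec:proofs}

The only analytic input to this section is the following lemma, whose proof we postpone to the Appendix.

\begin{lemma}\label{lem:dyn}
Let $x(0)$ be independent of $W$ and distributed according to a tempered Gibbs measure $\mu$. Then \eqref{eq:sde} has a unique solution such that, almost surely,
\begin{equation}\label{eq:growth}
\sup_i\sup_{t\le T}(1+|i|)^{-\epsilon}|x_i(t)|<\infty\qquad\text{for all }\epsilon,T>0.
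\end{equation}
It is a stationary Markov process. For finitely many $\chi_i\in\mcF$, $i\in\mcN$, and smooth real $\theta$,
\begin{equation}\label{eq:exp}
\E_\mu\exp\int_0^T\sum_i\Big(\theta(t)\,\delta_i\chi_i-\frac{\theta(t)^2}{\gamma_i}\chi_i^2\Big)(x(t))\,dt\le1.
\end{equation}
Consequently,
\begin{equation}\label{eq:KV}
\E_\mu\Big|\int_0^T\theta(t)\sum_i\delta_i\chi_i(x(t))\,dt\Big|^2\le2\int_0^T\theta^2\,dt\ \sum_i\frac{\mu(\chi_i^2)}{\gamma_i}.
\end{equation}
\end{lemma}

The rest of the argument has two parts. First we show that the brackets transfer information from the functions $\delta_i\chi$, $i\in\mcN$, to other observables. Then we apply this to spectral measures, to time averages and to stationary measures.

\subsection{Brackets as identities between observables}

Here is why one should expect Theorem \ref{thm:mix}. A function which is constant along the random trajectories cannot depend on the noisy coordinates, so it is annihilated by $\partial_i$, $i\in\mcN$. It is then annihilated by $A$, and so by all brackets. The difficulty is that such a function is merely measurable and depends on infinitely many variables. We therefore never differentiate it. We work instead with the adjoints of the vector fields, which up to sign are the operators $\delta_V$, and we apply them only to smooth local functions. A bracket relation then becomes an identity between such functions.

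\begin{remark}
The distinction between $\mcC$ and $\mcC^+$ is real. Consider \eqref{eq:phi} with $d=1$ and one bath at the origin. Every field in $\mcC$ is tangent to the set of configurations which are even in $y$, so $\partial_{p_1}\notin\mcC$. Even configurations evolve as a chain on the half-line. The equilibrium state of that chain is a tempered invariant measure of the full chain which is not Gibbs. Thus the conclusion of Theorem \ref{thm:rigid} fails here although Theorem \ref{thm:mix} applies. In particular, one bath cannot in general give uniqueness among all tempered invariant measures.
\end{remark}

\begin{lemma}\label{lem:alg}
For polynomial vector fields $V,W$, a polynomial $P$ and $\phi\in\mcF$,
\begin{align*}
\delta_{PV}\phi&=\delta_V(P\phi),\\
\delta_{[V,W]}\phi&=\delta_V\delta_W\phi-\delta_W\delta_V\phi,\\
\delta_{[A,V]}\phi&=A\delta_V\phi-\delta_VA\phi.
\end{align*}
\end{lemma}

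\begin{proof}
The first identity is the definition. We have $\delta_V\phi=V\phi+(\operatorname{div}V-VH)\phi$, so the second follows from $\operatorname{div}[V,W]=V\operatorname{div}W-W\operatorname{div}V$.

For the third, note that $a_i=-\sum_j\delta_jJ_{ij}$. For finite $\Lambda$, put $A'=-\sum_{i,j\in\Lambda}(\delta_jJ_{ij})\partial_i$. The $\delta_i$ commute and $J$ is antisymmetric, so
\[
\operatorname{div}A'-A'H=-\sum_{i,j\in\Lambda}\delta_i\delta_jJ_{ij}=0.
\]
Hence $\delta_{A'}=A'$, and the second identity gives the third with $A'$ in place of $A$. For fixed $V$ and $\phi$ and large $\Lambda$, this replacement changes none of the three terms.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $\mcR\subset\mcF$ be a linear subspace such that $L\mcR\subset\mcR$ and $\delta_i\mcF\subset\mcR$ for $i\in\mcN$.
\begin{enumerate}[(a)]
\item We have $\delta_V\mcF\subset\mcR$ for all $V\in\mcC$.
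\item If $\mcR$ is closed in $\mcF$ for the $L^2$ norm of a tempered Gibbs measure $\mu$, the same holds for all $V\in\mcC^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:gen}, $A\mcR\subset\mcR$. Lemma \ref{lem:alg} then shows that $\{V:\delta_V\mcF\subset\mcR\}$ is closed under the operations \eqref{eq:rules}. This proves (a).

For (b) we check \eqref{eq:cancel}. Suppose that $P\partial_i$ lies in this set, with $P\not\equiv0$ and $\partial_iP\equiv0$. For $\phi\in\mcF$ and $\epsilon>0$,
\[
\frac{P^2}{P^2+\epsilon}\,\delta_i\phi=\delta_{P\partial_i}\Big(\frac{P\phi}{P^2+\epsilon}\Big)\in\mcR.
\]
The finite-dimensional marginals of $\mu$ have densities, so $P\ne0$ almost surely. As $\epsilon\to0$, the left side converges to $\delta_i\phi$ in $L^2(\mu)$.
\end{proof}

\subsection{Mixing, rates and the Gibbs property}

\begin{proof}[Proof of Theorem \ref{thm:mix}]
Extend the stationary process to $t\in\RR$. The time shifts form a strongly continuous unitary group on the space of square integrable functionals of the path. Let $\mathcal A$ be its absolutely continuous subspace. It is closed and invariant under shifts. Put
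\[
\mcR=\{f\in\mcF:f(x(0))\in\mathcal A\}.
\]
This space is closed in $\mcF$ for the $L^2(\mu)$ norm. We check the other two hypotheses of Lemma \ref{lem:spread}.

Let $f=\delta_i\chi$ with $i\in\mcN$. By \eqref{eq:KV} and stationarity, $\int|\hat\theta|^2\,d\sigma_f\le C\|\theta\|_{L^2}^2$ for all complex $\theta\in C_c^\infty(\RR)$. Dilating and modulating a fixed $\theta$, we find that the convolutions of $\sigma_f$ with an approximate identity are uniformly bounded. So $\sigma_f$ has a bounded density, and $f\in\mcR$.

Now let $f\in\mcR$ be arbitrary, and consider the martingale
\[
M_t=f(x(t))-f(x(0))-\int_0^tLf(x(s))\,ds.
\]
For fixed $t$, the variable $M_t$ is orthogonal to its shifts by more than $t$. Its correlation function is thus compactly supported, and $M_t\in\mathcal A$. It follows that $t^{-1}\int_0^tLf(x(s))\,ds\in\mathcal A$. Letting $t\to0$ gives $Lf\in\mcR$.

By Lemma \ref{lem:spread}(b), $\delta_i\phi\in\mcR$ for all $i\in I$ and $\phi\in\mcF$. Suppose that $g\in L^2(\mu)$ is orthogonal to all these functions, and let $\Lambda$ be finite. Take $\phi$ to be a function of $x_\Lambda$ times a function of other coordinates. We find that, for almost every value of the coordinates outside $\Lambda$,
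\[
\int g\,\partial_i\big(\phi\,e^{-H^\Lambda}\big)\,dx_\Lambda=0\qquad\text{for all }i\in\Lambda,\ \phi\in C_c^\infty(\RR^\Lambda).
\]
So $g$ does not depend on $x_\Lambda$. As $\Lambda$ is arbitrary and the tail is trivial, $g$ is constant. The closed span of the $\delta_i\phi$ therefore contains every $f\in L^2(\mu)$ of mean zero, and $f(x(0))\in\mathcal A$ for all such $f$.

By the Riemann--Lebesgue lemma,
\[
\E_\mu\big[Y f(x(t))\big]\to\E_\mu[Y]\,\mu(f)
\]
for every $f\in L^2(\mu)$ and every square integrable functional $Y$. With the Markov property this gives mixing of the process, which proves (a). For (b), take $Y=g(x(0))$ and approximate $d\nu/d\mu$ in $L^1(\mu)$ by bounded functions $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Lemma \ref{lem:spread}(a), applied to $\mcR=L\mcF+\sum_{i\in\mcN}\delta_i\mcF$, gives \eqref{eq:decomp}. By It\^o's formula,
\[
\int_0^Tf\,dt=\big[\psi(x(T))-\psi(x(0))\big]-\sum_i\sqrt{2\gamma_i}\int_0^T\partial_i\psi\,dW_i+\int_0^T\sum_i\delta_i\chi_i\,dt.
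\]
The second moments of the three terms are at most $4\mu(\psi^2)$, $2T\sum\gamma_i\mu((\partial_i\psi)^2)$ and, by \eqref{eq:KV}, $2T\sum\gamma_i^{-1}\mu(\chi_i^2)$. The estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
For large $\Lambda$, the operator $\delta_V$ maps $C_c^\infty(\RR^\Lambda)$ into itself. By Lemma \ref{lem:alg}, if $V$ and $W$ are null, then so are $V+PW$ and $[V,W]$.

We show that $[A,V]$ is null too. Take $\Lambda$ large and $\phi\in C_c^\infty(\RR^\Lambda)$. The function
\[
\delta_VA\phi=A\delta_V\phi-\delta_{[A,V]}\phi
\]
is integrable, and $\nu(A\delta_V\phi)=0$. The function $A\phi$ depends on a finite set $\Lambda'\supset\Lambda$ of variables. Let $\zeta_n\in C_c^\infty(\RR^{\Lambda'\setminus\Lambda})$ take values in $[0,1]$ and tend pointwise to $1$. Then $\zeta_nA\phi\in C_c^\infty(\RR^{\Lambda'})$ and $V\zeta_n=0$, so
\[
\nu(\zeta_n\,\delta_VA\phi)=\nu\big(\delta_V(\zeta_nA\phi)\big)=0.
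\]
Dominated convergence gives $\nu(\delta_VA\phi)=0$, as required.

Thus all of $\mcC$ is null, and in particular every $\partial_i$ is null. Fix a finite $K\subset I$ and a large $\Lambda\supset K$. Testing with $\phi=e^{H^K}\psi$, $\psi\in C_c^\infty(\RR^\Lambda)$, we see that $e^{H^K}$ times the marginal of $\nu$ on $\RR^\Lambda$ has vanishing derivatives in the directions of $K$. So the conditional law of $x_K$ given $x_{\Lambda\setminus K}$ has density proportional to $e^{-H^K}$. Letting $\Lambda$ increase to $I$ shows that $\nu$ is Gibbs.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:dyn}]
Enlarge $R$ so that the drift of $x_i$ depends only on variables within distance $R$ of $i$. Let $m\ge1$ bound its degree, and put $\alpha=1/(2m)$.

We begin with a comparison. Suppose that two paths $x,x'$ have the same initial data and noise, and that they solve \eqref{eq:sde} for $|i|\le n$ and $t\le T$. Suppose also that they are bounded by $n^\alpha$ for $|i|\le n+R$. Then $D_r(t)=\max_{|i|\le r}\sup_{s\le t}|x_i(s)-x_i'(s)|$ satisfies
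\[
D_r(t)\le C\sqrt n\int_0^tD_{r+R}(s)\,ds,\qquad r\le n.
\]
Iterating $j=\lfloor n/(2R)\rfloor$ times gives, for large $n$,
\[
D_{n/2}(T)\le2n^\alpha\,(CT\sqrt n)^j/j!\le2^{-n}.\tag{A.1}
\]
This proves pathwise uniqueness under \eqref{eq:growth}.

For existence, let $\Lambda_n=\{i:|i|\le n+R\}$ and $\zeta_n=\prod_{i\in\Lambda_n}\zeta(x_i/n)$, where $\zeta\in C_c^\infty(\RR;[0,1])$ equals $1$ on $[-1,1]$. Freeze the coordinates outside $\Lambda_n$. Let $x^n$ be the diffusion started at $x(0)$, with noise terms $\sqrt{2\gamma_i}\,\zeta_n\,dW_i$ and generator
\[
L_n\phi=\sum_{i\in\Lambda_n}\gamma_i\,\delta_i(\zeta_n^2\partial_i\phi)-\sum_{i,j\in\Lambda_n}\delta_j(\zeta_nJ_{ij}\partial_i\phi).
\]
Given the frozen coordinates, its coefficients are smooth and compactly supported. Let $\mu_n$ be the corresponding conditional law of $x_{\Lambda_n}$ under $\mu$. In $L^2(\mu_n)$ the first sum is symmetric and the second is antisymmetric, and both annihilate constants. So $x^n(t)$ has law $\mu$ for all $t$.

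The drift of $x_i^n$ is bounded in each $L^p(\mu)$, uniformly in $i$ and $n$. By the Burkholder inequality, $\E\sup_{t\le T}|x_i^n(t)|^p\le C_{p,T}$. By the Borel--Cantelli lemma, almost surely for all large $n$, both $x^n$ and $x^{n+1}$ are bounded by $n^\alpha$ on $\Lambda_{n+1}\times[0,T]$. The cutoffs then equal $1$ near both paths, so both solve \eqref{eq:sde} for $|i|\le n$. By (A.1), each coordinate of $x^n$ converges uniformly on $[0,T]$.

The limit solves \eqref{eq:sde} and has law $\mu$ at all times. It obeys the same moment bounds, which imply \eqref{eq:growth}. It is a measurable function of $x(0)$ and $W$. By uniqueness, $x(s+\cdot)$ is the same function of $x(s)$ and of the increments of $W$ after time $s$. This gives stationarity and the Markov property.

To prove \eqref{eq:exp}, take $n$ large, fix the frozen coordinates and put
\[
G_n(t,x)=\sum_i\Big(\theta\,\delta_i(\zeta_n^2\chi_i)-\frac{\theta^2}{\gamma_i}\zeta_n^2\chi_i^2\Big).
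\]
Let $u(s,x)$ be the expectation of $\exp\int_s^TG_n(t,x^n(t))\,dt$ given $x^n(s)=x$. The function $u$ is smooth, equals $1$ outside a compact set, and solves $\partial_su+L_nu+G_nu=0$. Integration by parts gives
\[
\frac12\frac d{ds}\int u^2\,d\mu_n=\sum_i\int\zeta_n^2\Big(\sqrt{\gamma_i}\,\partial_iu+\frac{\theta\chi_iu}{\sqrt{\gamma_i}}\Big)^2d\mu_n\ge0,
\]
where $i$ ranges over $\mcN\cap\Lambda_n$. Since $u(T,\cdot)=1$, we get $\int u(0,\cdot)\,d\mu_n\le1$. Averaging over the frozen coordinates and applying Fatou's lemma as $n\to\infty$ gives \eqref{eq:exp}.

Finally, write the exponent in \eqref{eq:exp} as $Z-Q$, with $Z$ linear and $Q$ quadratic in $\theta$. Replacing $\theta$ by $\pm\epsilon\theta$ and averaging gives $\E[\cosh(\epsilon Z)e^{-\epsilon^2Q}]\le1$. Hence
\[
\tfrac12\E\big[Z^2e^{-\epsilon^2Q}\big]\le\epsilon^{-2}\E\big[1-e^{-\epsilon^2Q}\big]\le\E Q.
\]
Letting $\epsilon\to0$ gives \eqref{eq:KV}.
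\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:balance}]
Write $\partial_y=\partial_{p_y}$. Sums run over $y\in B\cap\Lambda$. Let $\mcH_\Lambda$ be the Hamiltonian of the isolated box, which contains only the bonds inside $\Lambda$, and let $A_\Lambda$ be its vector field.

We first show that the marginal of $\nu$ on $\Lambda$ has a Lebesgue density $\varrho$. The isolated box with its baths satisfies H\"ormander's parabolic bracket condition at every point. Indeed, from $\partial_{p_z}$ two brackets with the drift give $\partial_{q_z}$ and $\sum_{y\sim z}\partial_{p_y}$, modulo multiples of $\partial_{p_z}$. Starting from one face of the box, we obtain all directions layer by layer. By \cite{Hor}, the transition probabilities of the isolated box are absolutely continuous.

The process $x_\Lambda$ solves the equations of the isolated box with a continuous adapted drift added to the $W_y$, $y\in\partial\Lambda$. By Girsanov's theorem and localization, the joint law of $x_\Lambda(0)$ and the shifted noise on $[0,1]$ is absolutely continuous with respect to the joint law of $x_\Lambda(0)$ and $W$. So $x_\Lambda(1)$ has a density.

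Let $w_y$ be the conditional expectation, given $x_\Lambda$, of the force exerted on $y$ from outside $\Lambda$. It vanishes for $y\notin\partial\Lambda$, and $\nu(w_y^2)$ is bounded uniformly in $y$ and $\Lambda$. With $c_y=w_y-\gamma p_y$, invariance says that
\[
A_\Lambda\varrho=\sum\big(\kappa\,\partial_y^2\varrho-\partial_y(c_y\varrho)\big)\tag{A.2}
\]
in the sense of distributions. We claim that $\partial_y\varrho=v_y\varrho$ with $v_y\in L^2(\nu)$, and that
\[
\sum\nu\big((c_y-\kappa v_y)v_y\big)\ge0.\tag{A.3}
\]
Formally, this follows on multiplying (A.2) by $\log\varrho$.

To justify it, denote mollification by a subscript $\epsilon$. Since $A_\Lambda$ is smooth and $\varrho\in L^1$, the commutator $A_\Lambda\varrho_\epsilon-(A_\Lambda\varrho)_\epsilon$ tends to $0$ in $L^1_{\rm loc}$ \cite[Lemma II.1]{DL}. Take $\eta\in C_c^\infty((0,\infty);[0,1])$ and define $\Psi$ by $\Psi''(s)=\eta(s)^2/s$ and $\Psi(0)=\Psi'(0)=0$. Then $\Psi'$ and $\Psi(s)/s$ are bounded. Let $\zeta$ be a standard cutoff equal to $1$ on the ball of radius $r$. Mollify (A.2), multiply by $\zeta^2\Psi'(\varrho_\epsilon)$ and integrate by parts. With norms and inner products in $L^2(dx)$, we get
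\[
\kappa\sum\|g_y\|^2=\sum\langle g_y,k_y\rangle+e,
\]
where
\[
g_y=\zeta\,\eta(\varrho_\epsilon)\frac{\partial_y\varrho_\epsilon}{\sqrt{\varrho_\epsilon}},\qquad k_y=\zeta\,\eta(\varrho_\epsilon)\frac{(c_y\varrho)_\epsilon}{\sqrt{\varrho_\epsilon}},
\]
and
\[
\limsup_{\epsilon\to0}|e|\le C_\eta\int\Big(|A_\Lambda\zeta^2|+\sum\big(|\partial_y^2\zeta^2|+|c_y||\partial_y\zeta^2|\big)\Big)\varrho\,dx.
\]
The last integral tends to $0$ as $r\to\infty$, because $\nu$ is tempered. Also $k_y^2\le(c_y^2\varrho)_\epsilon$, which converges in $L^1$. So $k_y\to\zeta\eta(\varrho)c_y\sqrt\varrho$ in $L^2$ as $\epsilon\to0$. Finally, $g_y=\zeta\,\partial_y\Gamma(\varrho_\epsilon)$ with $\Gamma(s)=\int_0^s\eta(t)t^{-1/2}\,dt$, and $|\Gamma(s)-\Gamma(s')|\le2|s-s'|^{1/2}$.

Let $\eta$ increase to $1$. For each $\eta$, choose $r$ large and then $\epsilon$ small. Along the resulting sequence $e\to0$, while $k_y\to c_y\sqrt\varrho$ and $\Gamma(\varrho_\epsilon)\to2\sqrt\varrho$ in $L^2$. The $g_y$ are therefore bounded in $L^2$, and they converge weakly to $2\partial_y\sqrt\varrho$. Put $v_y=2\partial_y\sqrt\varrho/\sqrt\varrho$ on $\{\varrho>0\}$. Then $\partial_y\varrho=v_y\varrho$, and (A.3) follows from weak lower semicontinuity of the norm.

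It remains to add the energy balance. Integration by parts gives $\nu(v_yp_y)=-1$, and $\nu(L\mcH_\Lambda)=0$ gives $\sum(\kappa+\nu(c_yp_y))=0$. Together these say that
\[
\sum\nu\big((c_y-\kappa v_y)p_y\big)=0.
\]
Let $u_y=v_y+\beta p_y$, so that $c_y-\kappa v_y=w_y-\kappa u_y$. Adding $\beta$ times the last display to (A.3), we obtain
\[
\kappa\sum\nu(u_y^2)\le\sum_{y\in\partial\Lambda}\nu(w_yu_y).
\]
Since $\nu(\delta_{p_y}\phi)=-\nu(u_y\phi)$ for $\phi\in\mcF$ depending only on $\Lambda$, we have $\nu(u_y^2)=I_y(\Lambda)$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\end{document}
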